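\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathsf{E}}
\def\Gr{\mathbf{G}}
\def\X{\mathcal{X}}
\def\C{\mathcal{C}}
\def\n{\mathfrak{n}}
\def\a{\alpha}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\ov{\overline}
\def\SL{\mathrm{SL}}
\def\Tr{\mathrm{Tr}}
\def\hgt{\mathrm{ht}}

\title{On the number of Zaremba numerators for a fixed denominator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it\small
We show that for every large $q$ the number of reduced fractions $a/q$ with partial quotients at most $M$ is $(1+o(1))\varphi(q)q^{2w_M-2}$, provided $M/\sqrt{\log q\log\log q}\to\infty$. This determines the exact range of Hensley's law for the largest partial quotient when the denominator is fixed. If $q$ has a divisor of size $\exp(\Theta(\sqrt{\log q}))$, in particular if $q$ is smooth, then $M/\sqrt{\log q}\to\infty$ is enough. In these ranges the formula replaces the lower bounds $q^{2w_M-1-o(1)}$ of Shkredov, with no loss in $M$. The case of bounded $M$ is not reached.
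}

\section{Introduction}

For coprime integers $0<a<q$ write
\[
 \frac aq=[0;c_1,\dots,c_s],\quad c_s\ge2,\qquad M(a)=\max_j c_j,
\]
and let $R_M(q)$ be the number of such $a$ with $M(a)\le M$. Zaremba \cite{Z} conjectured that $R_5(q)>0$ for all $q\ge 2$. The expected size of $R_M(q)$ is $\varphi(q)q^{2w_M-2}$, see \cite{Ko}. Here $w_M$ is the Hausdorff dimension of the set of reals whose partial quotients do not exceed $M$, and by Hensley \cite{H2}
\begin{equation}\label{f:w}
 w_M=1-\frac{6}{\pi^2M}-\frac{72\log M}{\pi^4M^2}+O(M^{-2}).
\end{equation}

Bourgain and Kontorovich \cite{BK} proved that $R_{50}(q)>0$ for almost all $q$. For an individual denominator, Korobov \cite{Kor} and Rukavishnikova \cite{Ru} found $a$ with $M(a)\ll\log q$. Moshchevitin, Murphy and Shkredov \cite{MMS} saved a factor $\log\log q$ for a class of $q$ containing the primes, and in \cite{MMS0} they estimated $R_M(p)$ from above. For the same class Shkredov \cite[Theorems 7, 8]{Sh} gives
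\begin{equation}\label{f:Sh}
\begin{aligned}
 R_{M+2}(q)&\ge q^{2w_M-1-o(1)}&&\text{for } M\ge C\sqrt{\log q},\\
 R_{100M}(q)&\ge q^{2w_M-1-o(1)}&&\text{for } M\ge C,
\end{aligned}
\end{equation}
and asks for the true order of $R_M(q)$. Building on \cite{Sh}, Zhang \cite{Zh} states Zaremba's conjecture, with a large constant, for all $q$.

When $M\to\infty$, the factor $q^{2w_M-2}$ is itself $q^{o(1)}$, so \eqref{f:Sh} cannot detect it. Asymptotic formulae are available for much larger $M$. For $M\asymp\log q$ Hensley \cite{H1} proved, on average over $q$, that
\begin{equation}\label{f:law}
 R_M(q)\sim\varphi(q)\exp\left(-\frac{12\log q}{\pi^2M}\right).
\end{equation}
For fixed $q$, tail estimates are due to Aistleitner, Borda and Hauke \cite{ABH}. The recent Poisson limit theorem of El-Baz, Str\"ombergsson and Wu \cite{ESW} also concerns partial quotients of size $\log q$.

Our first result is an asymptotic formula for every denominator.

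\begin{theorem}\label{t:all}
Let $q$ be a sufficiently large integer and $\sqrt{\log q\log\log q}\le M\le\log^2q$. Then
\[
 R_M(q)=\varphi(q)\,q^{2w_M-2}\left(1+O\left(\frac{\sqrt{\log q\log\log q}}{M}\right)\right).
\]
\end{theorem}

This covers the whole range in which \eqref{f:law} is true.

\begin{corollary}\label{c:law}
Let $q\to\infty$ along any sequence and let $M=M(q)\to\infty$. Then \eqref{f:law} holds if and only if $M/\sqrt{\log q\log\log q}\to\infty$.
\end{corollary}

A suitable divisor of $q$ allows us to go further, into the range where the logarithmic term of \eqref{f:w} affects the answer.

\begin{theorem}\label{t:div}
Let $q$ be sufficiently large and have a divisor $m$ with $(\log q)^{1/2}\le\log m\le(\log q)^{2/3}$. Then for $\log m\le M\le\log^2q$
\[
 R_M(q)=\varphi(q)\,q^{2w_M-2}\left(1+O\left(\frac{\log m}{M}\right)\right).
\]
\end{theorem}

For example, if no prime factor of $q$ exceeds $\exp(\sqrt{\log q})$, then one can take $\log m\le2\sqrt{\log q}$. This includes $q=p^n$ with $n\ge\log p$. For these $q$ we get $R_M(q)\asymp\varphi(q)q^{2w_M-2}$ for all $M\ge C\sqrt{\log q}$, which is the range of the first bound in \eqref{f:Sh}.

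The statement one really wants is $R_M(q)\asymp\varphi(q)q^{2w_M-2}$ for a fixed $M$ and all large $q$. We do not prove it, and for bounded $M$ we do not improve the second bound in \eqref{f:Sh}. Remark \ref{r:limit} explains where the method stops.

Let us describe the proof. As in \cite{Mo,MMS,Sh}, the beginning of the expansion is read from $a/q$, the end is read from $\bar a/q$, and expansion in $\SL_2(\Z/q\Z)$ makes the two independent. A short middle interval remains. The difficulty is that the numerators with two good ends form a very thin set, and all of them might have a large quotient in the middle.

To exclude this we replace $a$ by $\ell a$, where $\ell$ runs over a large set $\Lambda$ of multipliers. The set of $\ell$ for which $\ell a/q$ has a large quotient at a given place lies in one of very few subsets of $\Lambda$. On the other hand, we prove that the $\ell$ with two good ends almost never concentrate on a prescribed subset. A union bound then shows that large quotients in the middle are at most a constant times as frequent as usual. Invariance under multiplication is a familiar tool for these rational points in ergodic theory, see \cite{ELS}. Here it is used with exponentially small errors.

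\begin{remark}
For $q$ which are not square--free we rely on the flattening theorem from the preprint \cite{Zh}, stated as Theorem \ref{t:flat} below. That theorem does not depend on \cite{Sh}. We use nothing from \cite[Sections 4, 5]{Sh}, a part which we were unable to verify. For the parameters of its Subsection 4.3, the coefficients of the identity $d(y,z)x+d(z,x)y+d(x,y)z=0$ appear to lie in the box where only the trivial relation is asserted.
\end{remark}

Throughout, $L=\log q$, $\la=1-w_M$, and the integers $q,M$ are large. We write $\bar a$ for the inverse of $a$, $\tau$ for the divisor function and $\E$ for an average. In particular, $\E_a$ is the average over units modulo $q$. Sets are identified with their characteristic functions. Implied constants are absolute unless a subscript is shown.

\section{Preliminary results}\label{sec:prelim}

Let $\Gr=\mathrm{PSL}_2(\R)$, with a left--invariant Riemannian metric, and $\Gamma=\mathrm{PSL}_2(\Z)$. Real matrices of positive determinant are regarded as elements of $\Gr$. Quotients of $\Gr$ by lattices carry the Haar probability measure. Put
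\[
 u_\a=\begin{pmatrix}1&\a\\0&1\end{pmatrix},\quad
 v_\a=\begin{pmatrix}1&0\\\a&1\end{pmatrix},\quad
 g_t=\begin{pmatrix}e^{-t/2}&0\\0&e^{t/2}\end{pmatrix},
\]
so that $u_\a g_ti=\a+ie^{-t}$. The {\it height} $\hgt(z)=\max_{\gamma\in\Gamma}\mathrm{Im}\,\gamma z$ is given by
\begin{equation}\label{f:ht}
 \hgt(\a+iy)=\max_{(x,p)=1}\frac{y}{(x\a-p)^2+x^2y^2},
\end{equation}
and its logarithm is $1$--Lipschitz in the hyperbolic metric. The points $a/q+iy$ and $-\bar a/q+i/(q^2y)$ are $\Gamma$--equivalent, whence
\begin{equation}\label{f:sym}
 \hgt(a/q+ie^{-t})=\hgt(\bar a/q+ie^{-(2L-t)}).
\end{equation}

Let $p_j/q_j$ be the convergents of $\a\in(0,1)$ and $\theta_j=1/(q_j|q_j\a-p_j|)$. Then $c_{j+1}\le\theta_j\le c_{j+1}+2$. By Legendre's theorem, for $y\le1$ only convergents can contribute more than $1$ to \eqref{f:ht}. The contribution of $p_j/q_j$ is at most $1/(q_j^2y)$. Its maximum is $\theta_j/2$ and is attained at $y=1/(q_j^2\theta_j)$.

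Let $|2H-M|\le2$. Define $\psi(z)$ to be $1$ if $\hgt(z)\le H$, $0$ if $\hgt(z)\ge H+1$, and linear in the height in between. This function is $M$--Lipschitz. For a closed interval $J$ put
\[
 \phi^H_J(x)=\min_{t\in J}\psi(xg_ti),\qquad x\in\Gamma\backslash\Gr.
\]
By the facts just recalled,
\begin{equation}\label{f:sand}
 \E_a\,\phi^{M/2-1}_{[0,2L]}(u_{a/q})\le\frac{R_M(q)}{\varphi(q)}\le\E_a\,\phi^{M/2+1}_{[0,2L]}(u_{a/q}).
\end{equation}

\begin{lemma}\label{l:metric}
For $t\ge0$ and $|2H-M|\le2$ one has
\[
 \int_0^1\phi^H_{[0,t]}(u_\a)\,d\a=\exp\left(-\la t+O\left(\frac t{M^2}+\frac{\log M}M\right)\right),
\]
and $\int_{\Gamma\backslash\Gr}\phi^H_{[0,t]}$ is bounded above by an expression of the same form.
\end{lemma}
\begin{proof}
Put $\eta=M^{-1}\log M$ and
\[
 \mathcal Tf(z)=\sum_{c\ge1}\frac{f(1/(c+z))}{(c+z)^2},\qquad
 \mathcal T_Mf(z)=\sum_{c\le M}\frac{f(1/(c+z))}{(c+z)^{2w_M}}.
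\]
The leading eigenvalue of $\mathcal T_M$ is $1$ (see \cite{H2}), so there is a probability measure $\varrho$ on $[0,1]$ with $\varrho(\mathcal T_Mf)=\varrho(f)$. In the uniform norm $\|\mathcal T-\mathcal T_M\|\ll1/M$ and $\|\mathcal T^j\|\le2$. Hence $\varrho(f)=\varrho(\mathcal T^jf)+O(j\|f\|_\infty/M)$.

The Gauss--Kuzmin--L\'evy theorem says that $\mathcal T^jf=\frac{\int f}{(1+z)\log2}+O(e^{-cj}\|f\|_{C^1})$. Taking $j\asymp\log M$ and comparing with $f=1$, we get
\begin{equation}\label{f:rho}
 \varrho(f)=\int_0^1f+O(\eta\|f\|_{C^1}).
\end{equation}

Fix the first $n\ge0$ partial quotients and let $X>q_n$. We claim that the conditional probability that all further quotients are at most $M$, until the denominator first reaches $X$, equals
\begin{equation}\label{f:cyl}
 (X/q_n)^{-2\la}(1+O(\eta)).
\end{equation}
Let $\gamma$ be the M\"obius map of $[0,1]$ onto the fixed cylinder, and let $h$ run over the maps of the admissible continuations. These continuations form a complete prefix code in the alphabet $\{1,\dots,M\}$. Therefore
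\[
 \sum_h\varrho\big(|\gamma'\circ h|\,|h'|^{w_M}\big)=\varrho(|\gamma'|).
\]
Also $|h'|=(q_n/X)^2M^{O(1)}$, so $|h'|^{\la}=(q_n/X)^{2\la}(1+O(\eta))$. The functions $|\gamma'|$ and $|(\gamma h)'|$ are multiples of $(1+\theta z)^{-2}$ with $0\le\theta\le1$. Applying \eqref{f:rho} to them gives \eqref{f:cyl}.

By \eqref{f:w} we have $w_{M\pm4}=w_M+O(M^{-2})$. If the quotients of $\a$ are at most $M-4$ until the denominator reaches $e^{t/2}$, then $\phi^H_{[0,t]}(u_\a)=1$. This proves the lower bound.

For the upper bounds we may assume that $t\ge10\log M$. Let $s\ge0$, suppose that $\phi^H_{[s,s+t]}(u_\a)>0$, and let $n$ be minimal with $q_n^2\ge e^s$. If $n\ge1$, then at $y=e^{-s}/(4M)$ the convergent $p_{n-1}/q_{n-1}$ contributes at least $\frac12\min\{yq_n^2,4M\}$ to the height. Hence $q_n^2\le8M^2e^s$.

Next, if $c_{j+1}>M+4$, then the height at $y=1/((M+4)q_j^2)$ exceeds $M/2+2$. Thus $c_{j+1}\le M+4$ whenever $j\ge n$ and $q_j^2\le e^{s+t}/(M+4)$. Now \eqref{f:cyl} bounds $\int_0^1\phi^H_{[s,s+t]}(u_\a)\,d\a$ as required, uniformly in $s$. It remains to take $s=0$, and then to let $s\to\infty$ and use the equidistribution of long closed horocycles in $\Gamma\backslash\Gr$, see \cite{Sa}.
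\end{proof}

The next estimate is of a standard kind, compare \cite{ABH}.

\begin{lemma}\label{l:first}
Let $|t-L|\le L/10$ and $1\le Y\le q^{1/10}$. The proportion of units $a$ with $\hgt(a/q+ie^{-t})\ge Y$ is $O(1/Y)$.
\end{lemma}
\begin{proof}
By \eqref{f:ht}, such an $a$ satisfies $ax\equiv y\pmod q$ with $1\le x\le X=\sqrt{e^t/Y}$ and $0<|y|\le X'=q/\sqrt{e^tY}$. Here $XX'=q/Y$ and $X,X'\ge q^{2/5}$. Necessarily $(x,q)=(y,q)=:d$, and a pair $(x,y)$ gives $\varphi(q)/\varphi(q/d)\le d$ units $a$.

For $d\le q^{1/4}$ inclusion--exclusion shows that there are $O(XX'\varphi(q/d)^2/q^2)$ pairs. They contribute $O(Y^{-1}\varphi(q)\varphi(q/d)/q)$, and $\sum_{d|q}\varphi(q/d)=q$. Each larger divisor $d$ contributes at most $2q^{3/4}/Y$.
\end{proof}

We need two spectral facts. Below $L^2_0$ is the space of functions of mean zero, and $\Gamma(\n)$ is the principal congruence subgroup.

\smallskip
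\noindent$\bullet$ For smooth $f_1,f_2\in L^2_0(\Gamma(\n)\backslash\Gr)$ one has
\begin{equation}\label{f:mix}
 |\langle f_1(\cdot\,g_t),f_2\rangle|\ll e^{-c|t|}\mathcal S(f_1)\mathcal S(f_2).
\end{equation}
Here $\mathcal S$ is an $L^2$--Sobolev norm of fixed order and the constants do not depend on $\n$. This follows from Selberg's $3/16$ theorem, see \cite[Section 9]{V}.

\noindent$\bullet$ Let $\sigma,\sigma'$ be integer matrices whose determinants are positive divisors of $\n$. Suppose that $\sigma\sigma'^{-1}$ is proportional to a primitive integer matrix of determinant $d$. Then for $f\in L^2_0(\Gamma\backslash\Gr)$
\begin{equation}\label{f:Hecke}
 \Big|\int_{\Gamma(\n)\backslash\Gr}f(\sigma x)\ov{f(\sigma'x)}\,dx\Big|\ll d^{-1/5}\|f\|_2^2.
\end{equation}
This is a weak form of the known bound for Hecke operators, see \cite{COU}.
\smallskip

Finally, we record a form of the shadowing lemma.

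\begin{lemma}\label{l:shadow}
Let $0\le t_1\le\dots\le t_n$, and let $\xi_1,\dots,\xi_n\in\Gr$ be $\eps$--close to $1$, where $n\eps$ is sufficiently small. Consider the broken path equal to $g_t$ on $[0,t_1]$ and to $g_{t_1}\xi_1g_{t_2-t_1}\cdots\xi_jg_{t-t_j}$ on $[t_j,t_{j+1}]$, where $t_{n+1}=\infty$. There is $\beta=O(n\eps)$ such that for all $t\ge0$ this path is $O(n\eps)$--close to $u_\beta g_t$.
\end{lemma}
\begin{proof}
We use induction on $n$. Let $\beta'$ correspond to the part of the path after $\xi_1$, with time counted from $t_1$. Write $\xi_1u_{\beta'}=u_{\beta''}b$, where $\beta''=\xi_1(\beta')=\beta'+O(\eps)$ and $b$ is lower triangular and $O(\eps)$--close to $1$. Put $\beta=e^{-t_1}\beta''$.

Before $t_1$ we have $g_t=u_\beta g_tu_{-\beta e^t}$ with $|\beta e^t|\le|\beta''|$. After $t_1$ the previous error is multiplied by $g_{t_1-t}bg_{t-t_1}$, which is again $O(\eps)$--close to $1$.
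\end{proof}

\section{On the independence of the two ends}\label{sec:ends}

Call an integer matrix, or a polynomial, {\it primitive modulo $d$} if it is nonzero modulo each prime factor of $d$. The following result is due to Zhang \cite[Section 2]{Zh}. Its square--free case is due to Bourgain, Gamburd and Sarnak \cite[Proposition 4.2]{BGS}.

\begin{theorem}\label{t:flat}
For any $\gamma,\kappa_0>0$ there are $\omega,\eta>0$ such that the following holds for all large $Q$. Let $\mu$ be a probability measure on $\SL_2(\Z/Q\Z)$ with $\|\mu\|_2>Q^{-3/2+\gamma}$. Suppose that
\begin{equation}\label{f:nc}
 \mu\{x:\Tr(Ax)\equiv b\pmod d\}<d^{-\kappa_0}
\end{equation}
for all $b$, all $A$ primitive modulo $Q$ and all $d\,|\,Q$ with $d>Q^\omega$. Then $\|\mu*\mu\|_2<Q^{-\eta}\|\mu\|_2$.
\end{theorem}

For prime $q$ the next proposition is essentially contained in \cite{MMS0,MMS}. Results of this type for general $q$ and $N=q^{c}$ are in \cite{Zh,ESW,KL}. We need $N=q^{o(1)}$ and cannot afford a factor $q^{\eps}$, so we give a proof along the same lines.

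\begin{proposition}\label{p:ends}
There is an absolute $\kappa>0$ with the following property. Let $N\le q$, $m\,|\,q$, $(D,q)=(r,m)=1$ and $1\le m,D,L\le N^\kappa$. Let $F_1,F_2:\R/\Z\to[-1,1]$ be $(q/N)$--Lipschitz. Then
\[
 \E_{a\equiv r\ (\mathrm{mod}\ m)}\,F_1(a/q)F_2(\ov{Da}/q)=\int F_1\int F_2+O(N^{-\kappa}).
\]
\end{proposition}

Let $P$ be a large integer and $1\le D\le P$. Denote by $\nu$ the law of $u_{-3s}v_{3D(t-t')}u_{3s'}$, where $s,s',t,t'$ are independent and uniform in $\{1,\dots,P\}$.

\begin{lemma}\label{l:nc}
There is an absolute $\kappa_0>0$ such that $\mu=\nu^{*j}$ satisfies \eqref{f:nc} whenever $d$ is large, $(d,D)=1$, $A$ is primitive modulo $d$ and $j\ge\log d/\log P$.
\end{lemma}
\begin{proof}
The property persists under further convolution, because $yA$ is primitive for $y\in\SL_2(\Z)$.

First let $d\le P^{50}$ (compare \cite[Lemma 3.2]{KL}). Consider a multilinear polynomial which is primitive modulo $d$, in $n$ variables running over intervals of length $P$. We claim that it vanishes modulo $d$ with probability $O_n(\tau(d)^{n-1}(P^{-1}+d^{-1/n}))$.

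Write it as $f_0+zf_1$, fix the variables other than $z$ and put $d'=(f_1,d)$. If $d'\le d^{1-1/n}$, then the probability in $z$ is at most $P^{-1}+d^{-1/n}$. Otherwise a zero requires $d'$ to divide both $f_0$ and $f_1$, which is impossible for $n=1$. For $n>1$ some combination $f_0+cf_1$ is primitive by the Chinese remainder theorem. We apply induction to it for each divisor $d'>d^{1-1/n}$, and the claim follows.

Now
\[
 u_xv_yu_z=\begin{pmatrix}1+xy&x+z+xyz\\y&1+yz\end{pmatrix}.
\]
So for fixed $t'$ the congruence in \eqref{f:nc} is multilinear in $s,t-t',s'$, and it becomes primitive after division by a divisor of $27$. Hence $\nu$ satisfies \eqref{f:nc} with $\kappa_0=1/100$.

Now let $d>P^{50}$ and $n=\lfloor\log d/(50\log P)\rfloor$. It suffices to treat $\nu^{*2n}$, which is supported on integer matrices of norm at most $P^{10n}$. As in \cite{BGS}, take five such matrices satisfying the congruence. The determinant of their four differences is divisible by $d$ and smaller than $d$, so it vanishes. Thus all solutions lie on a real hyperplane $\Tr(xA')=b'$ with $A'\ne0$.

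Let $U=\E_su_{3s}$ and $V=\E_tv_{3Dt}$ act on $\ell^2(\mathbb P^1(\mathbb C))$, and let $\Omega$ be the unit disc. The sets $u_{-3s}\Omega$ are pairwise disjoint, and so are the sets $v_{-3Dt}\Omega^c$. Hence
\[
 \|V^*U\|\le\|V^*1_{\Omega^c}\|+\|U^*1_\Omega\|\le2P^{-1/2}.
\]
It follows that for all $z,z'\in\mathbb P^1(\mathbb C)$
\begin{equation}\label{f:point}
 \nu^{*n}\{x:xz=z'\}\le\rho:=(4/P)^n.
\end{equation}

Let $x,y,y_1,y_2,y_3$ be independent with law $\nu^{*n}$, and let $\pi_0$ be the probability that $\Tr(xyA')=b'$. By H\"older's inequality, this equation holds for $y=y_1,\dots,y_k$ simultaneously with probability at least $\pi_0^k$.

Suppose that $A'=\xi\zeta^T$ has rank one. Unless $y_1\xi$ and $y_2\xi$ are proportional, the first two equations determine the row $\zeta^Tx$. So $\pi_0^2\le2\rho$ by \eqref{f:point}.

Suppose that $A'$ is invertible. If $y_1,y_2,y_3$ are linearly dependent, then either $y_2=\pm y_1$, or $y_3z=y_1z$ for a chosen fixed point $z$ of $y_1^{-1}y_2$. This has probability at most $2\rho$. Otherwise the three equations confine $x$ to an affine line. Either the line meets $\SL_2$ in at most two points, or its direction is a singular matrix, and then all its points agree on a nonzero vector. So $\pi_0^3\le4\rho$.

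In both cases $\pi_0<d^{-\kappa_0}$ for a small absolute $\kappa_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ends}]
Replace $F_1$ by its Fej\'er mean of degree $\lfloor q/\sqrt N\rfloor$, at a cost $O(L/\sqrt N)$, and put $F_0=F_1-\int F_1$. We will show that for every $j$ the function $f(a)=e^{2\pi ija/m}F_0(a/q)$ satisfies
\begin{equation}\label{f:bil}
 \sum_{(a,q)=1}f(a)F_2(\ov{Da}/q)\ll qN^{-3\kappa}.
\end{equation}
Since $mq/\varphi(q)\le N^{2\kappa}$, this allows us to replace $F_1$ by $\int F_1$. The same bound for the pair $(F_2,1)$ then allows us to replace $F_2$ by $\int F_2$.

On $\mathbb P^1(\Z/q\Z)$ define $f([a:1])=f(a)$ and $g([1:b])=F_2(\ov Db/q)$, and extend both functions by zero. The sum in \eqref{f:bil} is $\langle f,g\rangle$. Take $P=\lfloor N^{1/4}\rfloor$ and put
\[
 Uf=\E_{s\le P}\,e^{-6\pi ijs/m}f\circ u_{3s},\qquad Vg=\E_{t\le P}\,g\circ v_{3Dt}.
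\]
By the Lipschitz condition $\langle f,g\rangle=\langle V^*Uf,g\rangle+O(qP/N)$. The operator $U^*VV^*U$ is given by a complex measure $\tilde\nu$ with $|\tilde\nu|\le\nu$.

The level of an irreducible constituent $\pi$ of $\ell^2(\mathbb P^1(\Z/q\Z))$ is the least $Q\,|\,q$ such that $\pi$ factors through $\SL_2(\Z/Q\Z)$. It is known that $\dim\pi\ge Q^{1-o(1)}$, see \cite[Lemma 7.1]{BG} and the proof of \cite[Lemma 2.3]{KL}.

The frequencies of $F_0$ are nonzero and at most $q/\sqrt N$ in size. So if $Qm<\sqrt N$, then $f$ has zero sum on every class modulo $Q$, and it is orthogonal to all $u_Q$--invariant functions. Hence only levels $Q\ge P$ occur in $f$.

For such $Q$, apply Theorem \ref{t:flat} a bounded number of times with $\gamma=1/8$, using Lemma \ref{l:nc}. We find $n\ll\log Q/\log P$ with $\|\nu^{*n}\|_2\le Q^{-11/8}$ modulo $Q$. Since $\pi(\tilde\nu)$ is self--adjoint, Plancherel's identity gives
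\[
 \|\pi(\tilde\nu)\|^{2n}\le Q^3\|\nu^{*n}\|_2^2/\dim\pi\le Q^{-1/2}.
\]
Thus $\|V^*Uf\|\le P^{-c}\|f\|$ with an absolute $c>0$, and \eqref{f:bil} follows.
\end{proof}

\section{On large partial quotients in the middle of the expansion}\label{sec:middle}

\subsection{The multipliers}\label{ss:mult}

We treat both theorems at once.

\smallskip
{\it In the case of Theorem \ref{t:all}} put $B=\sqrt{L\log L}$, $K=L/B$ and $m=1$. Let $D$ be the product of the $\lceil200K\rceil$ least primes $p>32$ not dividing $q$. These primes are less than $L^2$, so $\log D\ll B$. Let $\Lambda$ be the set of divisors of $D$, and put
\[
 \sigma^+_\ell(z)=\ell z,\qquad\sigma^-_\ell(z)=(D/\ell)z.
\]

{\it In the case of Theorem \ref{t:div}} put $B=\log m$, $K=B/500$ and $D=1$. Let $\Lambda$ be the group of units $\ell\equiv1\pmod{q/m}$, so that $|\Lambda|\ge\varphi(m)$. Write $\ell=1+jq/m$ and $\bar\ell=1+j'q/m$. Given a unit $r$ modulo $m$, put
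\[
 \sigma^+_\ell(z)=z+jr/m,\qquad\sigma^-_\ell(z)=z+j'\bar r/m.
\]

In both cases, for $a\equiv r\pmod m$ we have
\begin{equation}\label{f:sigma}
 \ell a/q\equiv\sigma_\ell^+(a/q),\qquad\ov{\ell a}/q\equiv\sigma^-_\ell(\ov{Da}/q)\pmod1.
\end{equation}
Put $\n=Dm^2=e^{O(B)}$, $\X=\Gamma(\n)\backslash\Gr$ and $\eps=e^{-20K}$. In this section we assume that $500B\le M\le L^2$. Then
\begin{equation}\label{f:par}
 L^{1/3}\le K\le B\le L^{2/3},\qquad L\le B^2,\qquad q^{-2\la}\ge e^{-2K}.
\end{equation}

\begin{lemma}\label{l:Bessel}
Let $f\in L^2_0(\Gamma\backslash\Gr)$ and $\Theta\in L^2(\X)$ be real functions bounded by $1$. Then for either sign
\[
 \E_{\ell\in\Lambda}\Big|\int_\X f(\sigma^\pm_\ell x)\Theta(x)\,dx\Big|\le\eps.
\]
\end{lemma}
\begin{proof}
By the Cauchy--Schwarz inequality and \eqref{f:Hecke}, the square of the left--hand side is $O(\E_{\ell,\ell'}d^{-1/5})$, where $d$ is the determinant attached to $\sigma^\pm_\ell(\sigma^\pm_{\ell'})^{-1}$.

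In the first case $d=\ell\ell'/(\ell,\ell')^2$, and the average equals $\prod_{p|D}\frac12(1+p^{-1/5})\le(3/4)^{200K}$.

In the second case $d$ is the square of the denominator of the difference of two shifts. For a given $\ell$ this denominator exceeds $m^{1/4}$ for all but $m^{1/2}$ values of $\ell'$. So the average is $O(m^{-1/10})$.

Both bounds are $O(e^{-50K})$.
\end{proof}

\subsection{Chains of segments}

A {\it segment} is an interval $J\subseteq[0,L]$ with integer ends, marked by a sign $\pm$. For $\mathbf x=(x^+,x^-)\in\X^2$ put
\[
 f_{J,\ell}(\mathbf x)=\phi^{M/2}_J(\sigma^\pm_\ell x^\pm),\qquad p_J=\int_{\Gamma\backslash\Gr}\phi_J^{M/2},\qquad f_{\emptyset,\ell}=1.
\]
Let $\Delta=\lceil C_0K\rceil$, where $C_0$ is a large absolute constant.

A {\it chain} is a sequence of segments $I_1,\dots,I_h$ together with subsegments $I'_j\subseteq I_j$ of the same signs, possibly empty. We require that the positive segments come first, and that the segments of each sign are in increasing order with gaps at least $\Delta$. Given a chain and a set $\C\subseteq\Lambda$, put
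\begin{equation}\label{f:Y}
 Y_j=\E_{\ell\in\Lambda}\,\C(\ell)\,(f_{I_j,\ell}-p_{I_j})\prod_{n<j}f_{I'_n,\ell}.
\end{equation}
Each $Y_j$ is usually small. The next lemma shows that the savings for different $j$ multiply.

\begin{lemma}\label{l:chain}
Let $S\subseteq\{1,\dots,h\}$, $|S|=k$ and $h\le k+1\le L$. Then
\[
 \int_0^1\!\!\int_0^1\prod_{j\in S}Y_j(u_\a,u_\beta)^2\,d\a\,d\beta\le e^{O(B)-19Kk}.
\]
\end{lemma}
\begin{proof}
Write $I_n=[s_n,t_n]$. We first replace the two geodesics by a Markov chain $y_1,\dots,y_h$ on $\X$. For the first segment of each sign let $y_n$ be a new independent Haar point. If $I_n$ and $I_{n+1}$ have the same sign, put
\[
 y_{n+1}=y_n\,g_{t_n-s_n}\,\xi_n\,g_{s_{n+1}-t_n}\,\xi'_n.
\]
Here the $\xi_n,\xi'_n$ are independent, and their density is a smooth bump on the $\eps$--ball around $1$.

Let $\Pi$ be the projection onto constants in $L^2(\X)$, and write the transition operators as $\Pi+Z_n$. Averaging over $\xi_n$ or $\xi_n'$ maps $L^2$ to the Sobolev space with norm $\eps^{-O(1)}$. So \eqref{f:mix} gives $\|Z_n\|\le\eps^{-O(1)}e^{-c\Delta}\le\eps^2$ if $C_0$ is large enough.

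Define $\tilde Y_j$ by \eqref{f:Y}, evaluating the functions attached to $I_n$ and $I'_n$ at $y_ng_{-s_n}$ instead of $x^\pm$. We claim that for every $S'\subseteq S$
\begin{equation}\label{f:noisy}
 \E\prod_{j\in S'}\tilde Y_j^2\le2^h(2\eps)^{|S'|}.
\end{equation}
Expand the squares, using variables $\ell_j,\ell'_j$ for $j\in S'$. The left--hand side is at most the average over these variables of
\begin{equation}\label{f:op}
 |\langle1,\Theta_1(\Pi+Z_1)\Theta_2\cdots(\Pi+Z_{h-1})\Theta_h1\rangle|.
\end{equation}
Here $\Theta_n$ is multiplication by the product of all factors depending on $y_n$. It is bounded by $1$ and involves only the variables $\ell_j,\ell_j'$ with $j\ge n$. For $n\in S'$ the variable $\ell_n$ enters $\Theta_n$ only through the factor $f_{I_n,\ell_n}-p_{I_n}$.

Open the brackets in \eqref{f:op}. In each term, an operator $\Theta_n$ with no $Z$ next to it gives the factor $|\int\Theta_n|$. Each $Z$ gives a factor $\eps^2$ and has two neighbours. Therefore \eqref{f:op} is at most
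\[
 2^h\prod_{n\in S'}\Big(\Big|\int\Theta_n\Big|+\eps\Big).
\]
Average over the $\ell_n$, $n\in S'$, in increasing order of $n$. At each step only one remaining factor depends on $\ell_n$, and by Lemma \ref{l:Bessel} its average is at most $2\eps$. This proves \eqref{f:noisy}.

Now fix all $\xi_n,\xi_n'$ and apply Lemma \ref{l:shadow} to each sign. We obtain points $x^\pm$ such that $y_ng_t$ is $O(h\eps)$--close to $x^\pm g_{s_n+t}$ for $0\le t\le t_n-s_n$. They are right translates of the two initial Haar points by elements depending only on the $\xi_n,\xi'_n$. Hence $\mathbf x=(x^+,x^-)$ is Haar distributed on $\X^2$. Since $\psi$ is $M$--Lipschitz,
\[
 Y_j(\mathbf x)=\tilde Y_j+O(Mh^2\eps).
\]

Finally, let $b,b'$ be lower triangular and $\eps$--close to $1$. Then
\[
 Y_j(u_\a,u_\beta)=Y_j(u_\a b,u_\beta b')+O(Mh\eps).
\]
If $\a,\beta,b,b'$ are uniformly distributed, then $(u_\a b,u_\beta b')$ has density $O(\n^6\eps^{-4})$ on $\X^2$. The two errors together are less than $\sqrt\eps$. By \eqref{f:noisy} the integral in the lemma is
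\[
 \ll\n^6\eps^{-4}\,2^k\,\E\prod_{j\in S}(\tilde Y_j^2+\eps)\le\n^6\eps^{-4}\,2^{k+h}(3\eps)^k,
\]
as required.
\end{proof}

\subsection{A large deviation estimate}

Let $W=C_1B$ and $T=\lfloor L-W\rfloor$, where the constant $C_1$ is chosen below. The condition that both ends of the expansion are good is expressed by
\[
 \Phi(a)=\phi^{M/2-1}_{[0,T]}(u_{a/q})\,\phi^{M/2-1}_{[0,T]}(u_{\bar a/q}).
\]

\begin{lemma}\label{l:LD}
Let $A\ge1$. Let $C_1$ be sufficiently large in terms of $A$, and $q$ in terms of $C_1$. For every unit $r$ modulo $m$ and every $\C\subseteq\Lambda$ the inequality
\begin{equation}\label{f:LD}
 \E_{\ell\in\Lambda}\,\C(\ell)\Phi(\ell a)\ll_{C_1}q^{-2\la}\frac{|\C|}{|\Lambda|}+e^{-5K}
\end{equation}
holds for all units $a\equiv r\pmod m$, apart from a proportion at most $e^{-AB}$.
\end{lemma}
\begin{proof}
Put $\delta=e^{-6K}$, $T_0=\lceil\log D\rceil$ and $k=\lceil C_2B/K\rceil$, where $C_2=C_2(A)\le C_1$. All functions are evaluated at $\mathbf x=(u_{a/q},u_{\ov{Da}/q})$. The maps $\sigma_\ell^\pm$ shift time by an amount in $[0,\log D]$. So by \eqref{f:sigma}
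\begin{equation}\label{f:dom}
 \Phi(\ell a)>0\quad\Longrightarrow\quad f_{J,\ell}=1\ \text{ for all segments }J\subseteq[T_0,T].
\end{equation}

We scan $[T_0,T]$ twice, first with the sign $+$ and then with the sign $-$, and update a weight $w$ on $\Lambda$. Initially $w=\C$. Call a segment $J$ {\it irregular} for the current weight if
\[
 |\E_\ell\,w(\ell)(f_{J,\ell}-p_J)|>\delta.
\]
Each scan starts at $s=T_0$. At every step we look for the least integer $t\in[s,T]$ such that $[s,t]$ is irregular.

\smallskip
\noindent$\bullet$ If there is none, multiply $w(\ell)$ by $f_{[s,T],\ell}$ and end the scan.

\noindent$\bullet$ Otherwise record $[s,t]$, multiply $w(\ell)$ by $f_{[s,t-1],\ell}$ and replace $s$ by $t+\Delta$. End the scan if now $s>T$.
\smallskip

Suppose that fewer than $k$ segments are recorded. Every nonempty segment $J$ used to update the weight is regular, so the update changes $\E w$ to at most $p_J\E w+\delta$. There are at most $k+1$ such segments, and their total length is at least
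\[
 2(T-T_0)-k(\Delta+1)=2L-O_{C_1}(B).
\]
By Lemma \ref{l:metric} and \eqref{f:par}, the product of the $p_J$ is at most
\[
 q^{-2\la}\exp\left(O_{C_1}\left(\frac BM+\frac L{M^2}+\frac{k\log M}M\right)\right)\ll_{C_1}q^{-2\la}.
\]
By \eqref{f:dom} the final weight is at least $\C(\ell)\Phi(\ell a)$. Since $(k+1)\delta\le e^{-5K}$, we get \eqref{f:LD}.

Suppose now that at least $k$ segments are recorded. Take the first $k$ of them, and add the terminal regular segment of the first scan if there is one before the $k$th. Together with the subsegments used in the updates, they form a chain. For this chain $|Y_j|>\delta$ on a set $S$ of $k$ indices. There are $L^{O(k)}$ choices of the chain and of $S$. Hence the exceptional proportion is at most
\[
 L^{O(k)}\delta^{-2k}\max\ \E_{a\equiv r}\prod_{j\in S}Y_j(u_{a/q},u_{\ov{Da}/q})^2,
\]
the maximum being taken over these choices.

After expanding, the product is an average of functions $F_1(a/q)F_2(\ov{Da}/q)$. Here $F_1,F_2$ are $1$--periodic, bounded by $1$ and $O(k^2Me^T)$--Lipschitz. For large $C_1$, Proposition \ref{p:ends} applies with $N=e^{W/2}$. Combining it with Lemma \ref{l:chain}, we bound the exceptional proportion by
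\[
 e^{O(B)-6Kk}+e^{13Kk-\kappa W/2}.
\]
It remains to choose first $C_2$ and then $C_1$ sufficiently large.
\end{proof}

\subsection{The conditional frequency of large quotients}

Let $E_t$ be the set of units $a$ with $\hgt(a/q+ie^{-t})\ge M/5$.

\begin{proposition}\label{p:middle}
If $C_1$ is a sufficiently large absolute constant, then for $|t-L|\le L/10$
\[
 \E_a\,\Phi(a)E_t(a)\ll q^{-2\la}/M.
\]
\end{proposition}
\begin{proof}
Put $z_\ell=i/\ell$ in the case of Theorem \ref{t:all} and $z_\ell=i$ in the case of Theorem \ref{t:div}. Let $a\equiv r\pmod m$ and $x_a=u_{a/q}g_t\in\X$. By \eqref{f:sigma},
\[
 \hgt(\ell a/q+ie^{-t})=\hgt(\sigma^+_\ell x_az_\ell).
\]

Let $\mathcal U$ be the set of elements of $\Gr$ which move each $z_\ell$ by at most $1/2$. It contains a ball of radius $\gg1/D$ around $1$. So $\{x\in\X:\hgt(xi)\le e^{5K}\}$ can be covered by $O(\n^3D^3e^{5K})\le e^{A_0B}$ sets $x_0\,\mathcal U$, where $A_0$ is absolute. To each centre $x_0$ attach the set
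\[
 \C(x_0)=\{\ell\in\Lambda:\hgt(\sigma_\ell^+x_0z_\ell)\ge M/10\}.
\]
If $x_a\in x_0\,\mathcal U$, then, because $e^{1/2}<2$,
\begin{equation}\label{f:cont}
 \{\ell:\ell a\in E_t\}\subseteq\C(x_0)\subseteq\{\ell:\hgt(\ell a/q+ie^{-t})\ge M/20\}.
\end{equation}

For each $r$ apply Lemma \ref{l:LD} with $A=A_0+5$ to all the sets $\C(x_0)$. Apart from a proportion $e^{-5B}$ of the units $a$, inequality \eqref{f:LD} holds for all these sets simultaneously. By Lemma \ref{l:first}, the point $x_a$ is uncovered for a proportion $O(e^{-5K})$ of the units.

Multiplication by $\ell$ permutes the units. Hence \eqref{f:cont} gives
\begin{align*}
 \E_a\Phi(a)E_t(a)&=\E_a\E_\ell\,\Phi(\ell a)E_t(\ell a)\\
 &\ll q^{-2\la}\,\E_\ell\E_a1_{\{\hgt(\ell a/q+ie^{-t})\ge M/20\}}+e^{-5K}.
\end{align*}
By Lemma \ref{l:first} and \eqref{f:par} this is $O(q^{-2\la}/M)$.
\end{proof}

\section{The proofs of Theorems \ref{t:all}, \ref{t:div} and Corollary \ref{c:law}}

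\subsection{The proof of Theorems \ref{t:all} and \ref{t:div}}

With $B$ as in Subsection \ref{ss:mult}, we must show that $R_M(q)/\varphi(q)=q^{-2\la}(1+O(B/M))$ for $B\le M\le L^2$. Keep $W=C_1B$ and $T=\lfloor L-W\rfloor$.

Apply Proposition \ref{p:ends} with $m=D=1$ and $N=e^{W/2}$, and then Lemma \ref{l:metric}. For $H=M/2\pm1$ we get
\begin{equation}\label{f:far}
\begin{split}
 \E_a\,&\phi^H_{[0,T]}(u_{a/q})\,\phi^H_{[0,T]}(u_{\bar a/q})\\
 &=q^{-2\la}\exp\left(O\left(\frac{W+\log M}M+\frac L{M^2}\right)\right)+O(e^{-\kappa W/2}).
\end{split}
\end{equation}
Since $L\le B^2$, we have $L/M^2\le B/M$ and $q^{-2\la}\ge e^{-2B}$. So for large $C_1$ the right--hand side is $q^{-2\la}(1+O(B/M))$.

If $M(a)\le M$, then by \eqref{f:sym} both factors on the left equal $1$ for $H=M/2+1$. This proves the upper bound.

The lower bound is trivial for $M<500B$, so let $M\ge500B$. If $a$ lies in none of the sets $E_t$ with $t\in\Z$ and $|t-L|\le W+2$, then the height on $[T,2L-T]$ is at most $e^{1/2}M/5\le M/2-1$. Thus, by \eqref{f:sand} and \eqref{f:sym},
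\[
 \frac{R_M(q)}{\varphi(q)}\ge\E_a\Phi(a)-\sum_{|t-L|\le W+2}\E_a\Phi(a)E_t(a).
\]
The first term is given by \eqref{f:far}. By Proposition \ref{p:middle} the sum is $O(q^{-2\la}B/M)$. This completes the proof. \qed

\subsection{The proof of Corollary \ref{c:law}}

By \eqref{f:w},
\begin{equation}\label{f:second}
 q^{-2\la}=\exp\left(-\frac{12L}{\pi^2M}-\frac{144L\log M}{\pi^4M^2}+O\left(\frac L{M^2}\right)\right).
\end{equation}
Let $M/\sqrt{L\log L}\to\infty$. For $M\le L^2$ formula \eqref{f:law} follows from Theorem \ref{t:all} and \eqref{f:second}. For larger $M$ both sides are $(1+o(1))\varphi(q)$ by monotonicity.

Conversely, suppose that $M\ll\sqrt{L\log L}$ along a subsequence. Formula \eqref{f:far} remains valid with $W=CL/M$, where $C$ is a large constant. It gives
\[
 R_M(q)\le\varphi(q)q^{-2\la}\exp(O(L/M^2)).
\]
By \eqref{f:second}, the ratio of the two sides of \eqref{f:law} is then at most $\exp(-L\log M/M^2)$, which is bounded away from $1$. \qed

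\begin{remark}\label{r:limit}
The numerators with two good ends have density $\exp(-\Theta(L/M))$. So Proposition \ref{p:ends} requires a free interval of length $W\gg L/M$, while our last step requires $W/M$ to be small. This is why the argument stops at $M\asymp\sqrt{\log q}$, a threshold already noted in \cite{Sh}.

The additional factor $\sqrt{\log\log q}$ in Theorem \ref{t:all} comes from the maximal order of the divisor function. We need $\exp(CL/M)$ multipliers dividing one number $D$, and then $W\gg\log D$.
\end{remark}

\end{document}
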